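\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\NA}{\overline{\operatorname{NA}}}

\title[Minimal models of generalized K\"ahler 3-folds]{Existence and Non-existence of Minimal Models for Generalized K\"ahler 3-folds}
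\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article we determine which pseudo-effective generalized klt pairs $(X,B+\bbeta)$ on compact K\"ahler 3-folds have a log terminal model. No bigness or rationality is assumed. When such a model exists, every MMP terminates. We also construct smooth projective examples with no minimal model in every dimension $\geq 3$, which disproves conjectures of Hacon--Xie and Hacon--Wang. As an application, minimal models of generalized K\"ahler 3-folds are connected by flops.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The aim of this article is to settle the existence problem for minimal models of generalized klt K\"ahler 3-folds. Das, Hacon and Y\'a\~nez \cite{DHY23} introduced generalized pairs $(X,B+\bbeta)$ whose nef part is a b-(1,1) current. They proved that a pseudo-effective generalized klt 3-fold has a good log terminal model if $\bbeta_X$ or $K_X+B+\bbeta_X$ is big \cite[Theorem 1.2]{DHY23}, and they left the termination of flips open.

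Hacon and Xie \cite{HX26} extended this existence theorem to all dimensions, assuming that $B+\bbeta_X$ or $K_X+B+\bbeta_X$ is big. They conjectured that log terminal models exist and flips terminate without any bigness \cite[Conjectures 1.14 and 1.15]{HX26}; termination is also \cite[Conjecture 1.3]{HW26}. Much is known when the nef part is rational. Minimal models exist in all dimensions for K\"ahler klt $\Q$-pairs \cite{HW26} and for projective generalized lc $\Q$-pairs \cite{OAI26a}. Flips terminate for generalized lc K\"ahler 4-folds with rational boundary and $\Q$-Cartier nef part \cite{OAI26b}. They also terminate for projective generalized lc 3-folds whose nef part is NQC, i.e.\ a non-negative combination of nef rational classes \cite{CT23}.

For arbitrary nef parts we find an obstruction, and we show that in dimension $3$ it is the only one. Let $S$ be a prime divisor on a compact K\"ahler 3-fold, $\hat S\to S$ a resolution, and $\gamma$ a $(1,1)$ class on the 3-fold. We say that $\gamma$ is \emph{effective on $S$} if $\gamma|_{\hat S}$ is the class of an effective $\R$-divisor, possibly zero. We say that a nef class $\gamma$ is \emph{wild on $S$} if $(\gamma|_{\hat S})^2=0$ and $\gamma|_{\hat S}$ is not a real multiple of a class in $H^2(\hat S,\Q)$. Neither notion depends on $\hat S$.

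\begin{theorem}\label{thm:main}
Let $(X,B+\bbeta)$ be a generalized klt compact K\"ahler 3-fold such that $\alpha=K_X+B+\bbeta_X$ is pseudo-effective. Let $\nu:W\to X$ be a log resolution and $\nu^*\alpha=P+N$ the Boucksom-Zariski decomposition. The following are equivalent:
\begin{enumerate}
\item $(X,B+\bbeta)$ has a log terminal model.
\item $(X,B+\bbeta)$ has a weak log canonical model.
\item $P$ is effective on every component of $N+\Ex(\nu)$.
\item Every $\alpha$-MMP starting from a small strongly $\Q$-factorial modification of $X$ terminates.
\end{enumerate}
If they fail, then some component $S$ of $N+\Ex(\nu)$ is a rational surface on which $\bbeta_W$ is wild. Moreover, $\bbeta_W|_{\hat S}$ is orthogonal to $K_{\hat S}$ and is the positive part of $P|_{\hat S}$.
\end{theorem}

The obstruction does occur, even for smooth projective varieties without boundary. Hence the three conjectures quoted above are false.

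\begin{theorem}\label{thm:example}
For every $n\geq 3$ there are a smooth projective $n$-fold $X$ with $\kappa(X)=0$ and a nef $\R$-divisor $M$ on $X$ such that the generalized klt pair $(X,0+\overline M)$ has no weak log canonical model. Every $(K_X+M)$-MMP leads to an infinite sequence of flips.
\end{theorem}

Wild divisors are also the only cause of infinite sequences of flips, whether or not the pair is pseudo-effective.

\begin{theorem}\label{thm:term}
Let $(X,B+\bbeta)$ be a strongly $\Q$-factorial generalized klt compact K\"ahler 3-fold and $\alpha=K_X+B+\bbeta_X$. Assume that one of the following holds on some log resolution $\nu:W\to X$:
\begin{enumerate}
\item[(a)] $\bbeta_W$ is not wild on any $\nu$-exceptional divisor, or
\item[(b)] $\nu^*\alpha\equiv Q+N$, where $N\geq 0$ is an $\R$-divisor and $Q$ is a nef class which is not wild on any $\nu$-exceptional divisor.
\end{enumerate}
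Then every sequence of $\alpha$-flips is finite. In particular, this is so if $\alpha$ is big, if $B+\bbeta_X$ is big, or if $\bbeta_W$ is NQC.
\end{theorem}

For projective klt pairs with big boundary, termination of all flips is a theorem of Hashizume in every dimension \cite{Has26}.

By \cite[Theorem 1.4]{DHY23}, minimal models are connected by flips, flops and inverse flips. Flops were shown to suffice under an extra hypothesis, which holds for good minimal models. Theorem \ref{thm:term} allows us to drop it.

\begin{theorem}\label{thm:flops}
For $i=1,2$ let $(X_i,B_i+\bbeta)$ be a strongly $\Q$-factorial generalized klt compact K\"ahler 3-fold with $K_{X_i}+B_i+\bbeta_{X_i}$ nef. Let $\phi:X_1\bir X_2$ be a small bimeromorphic map with $\phi_*B_1=B_2$. Then $\phi$ is a composite of finitely many flops.
\end{theorem}

Several ideas in the proofs have earlier sources. The invariant in Proposition \ref{pro:stable} is a variant of Shokurov's difficulty, and we take the use of weights and echoes from Alexeev--Hacon--Kawamata \cite{AHK07}; see also \cite{Kaw92}. Running an MMP along the rays that are trivial for a nef class, and the problem that such rays may be missing, go back to Birkar--Hu \cite{BH14}. The NQC condition of Han--Li \cite{HL22} was designed to avoid this problem. The variety in Theorem \ref{thm:example} is a quotient of the type studied by Ueno. Lesieutre \cite{Les18} used a closely related quotient to produce infinitely many flipping curves on a single terminal 3-fold. The proof of Theorem \ref{thm:flops} follows the strategy of Kawamata \cite{Kaw08}.

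Our positive results are limited to generalized klt 3-folds. We do not know whether every pseudo-effective pair of this kind has a Zariski decomposition with nef positive part on some resolution, as our example does.

The article is arranged as follows. Section \ref{sec:prelim} collects the results that we use. Theorems \ref{thm:term}, \ref{thm:main}, \ref{thm:example} and \ref{thm:flops} are proved in Subsections \ref{ss:term}, \ref{ss:ltm}, \ref{ss:example} and \ref{ss:flops}, respectively. Subsection \ref{ss:example} depends only on Section \ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}
We use the definitions of generalized pairs, strongly $\Q$-factorial varieties and models in \cite[Section 2]{DHY23}. Varieties are normal and compact, and curves are compact and irreducible. A \emph{class} is an element of $H^{1,1}_{\rm BC}$, and $\equiv$ denotes equality of classes. A subset of $[0,\infty)$ is \emph{locally finite} if it meets every bounded interval in a finite set. The additive monoid generated by such a set is again locally finite.

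\subsection{Generalized Pairs and the MMP}
A \emph{log resolution} of a generalized K\"ahler pair $(X,B+\bbeta)$ is a projective resolution $\nu:W\to X$ such that $\bbeta$ descends to $W$, the exceptional locus $\Ex(\nu)$ is a divisor, and $\nu^{-1}_*B+\Ex(\nu)$ has simple normal crossings (snc). We call $\alpha=K_X+B+\bbeta_X$ the \emph{adjoint class} and write $\nu^*\alpha=K_W+B_W+\bbeta_W$.

Unlike \cite{DHY23}, we work with \emph{log} discrepancies $a(E,X,B+\bbeta)=1-\mult_EB_W$. If the pair is generalized klt, these have a positive lower bound, and only finitely many exceptional divisors have log discrepancy $\leq 1$ (cf.\ \cite[Proposition 2.36]{KM98}). If moreover $X$ is strongly $\Q$-factorial, then $\bbeta_X$ is a class and the negativity lemma gives
\begin{equation}\label{eq:Phi}
\nu^*\bbeta_X\equiv\bbeta_W+\Phi,\qquad a(E,X,B+\bbeta)=a(E,X,B)-\mult_E\Phi,
\end{equation}
where $\Phi\geq 0$ is $\nu$-exceptional. In particular $(X,B)$ is klt.

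\begin{theorem}\label{thm:known}
Let $(X,B+\bbeta)$ be a generalized klt K\"ahler 3-fold with adjoint class $\alpha$.
\begin{enumerate}
\item $X$ has a small strongly $\Q$-factorial modification. It also has a strongly $\Q$-factorial modification which extracts exactly the exceptional divisors of log discrepancy $\leq 1$.
\end{enumerate}
Assume now that $X$ is strongly $\Q$-factorial.
\begin{enumerate}
\setcounter{enumi}{1}
\item Every $\alpha$-negative extremal ray $R$ of $\NA(X)$ is spanned by a rational curve $C$ with $\alpha\cdot C\geq -6$.
\item Such a ray has a contraction $X\to Z$ onto a K\"ahler variety, and classes trivial on $R$ descend to $Z$. If the contraction is small, its flip exists. A flip or a divisorial contraction yields a strongly $\Q$-factorial generalized klt K\"ahler pair.
\item If $\alpha$ is pseudo-effective and $\omega$ is a K\"ahler class with $\alpha+\omega$ nef, then there is an $\alpha$-MMP with scaling of $\omega$ which either terminates or has scaling numbers tending to $0$.
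\item Every sequence of $(K_X+B)$-flips is finite.
\end{enumerate}
\end{theorem}
\begin{proof}
Parts (1) and (2) are \cite[Theorems 3.12 and 1.6]{DHY23}. For (3) see \cite[Theorem 1.1]{DHY23} and \cite[Theorem 1.4 and Proposition 4.2]{HX26}. Part (4) follows from \cite[Theorem 1.5]{HX26}, as explained in \cite[\S1.1]{HW26}. Part (5) is \cite[Theorem 3.3]{DO23}; see \cite[\S3.1]{DHY23} for real coefficients.
\end{proof}

An MMP contains only finitely many divisorial contractions. Log discrepancies do not decrease along an MMP, and a flip strictly increases the log discrepancy of every divisor centered in the flipping or the flipped locus.

\subsection{Boucksom-Zariski Decomposition}
For a pseudo-effective class $\alpha$ on a compact K\"ahler manifold we write $\alpha=P(\alpha)+N(\alpha)$ for the decomposition of \cite{Bou04}. The class $P(\alpha)$ is modified nef, and it is nef if the manifold is a surface. Thus a pseudo-effective class on a surface is negative on only finitely many curves. A modified nef class is pseudo-effective on every prime divisor \cite[Proposition 2.4]{Bou04}, so it is non-negative on a general member of a family of curves covering a divisor. If $\alpha\equiv\gamma+D$ with $\gamma$ modified nef and $D\geq 0$, then $N(\alpha)\leq D$.

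\begin{lemma}\label{lem:BZ}
Let $q:V\to X$ be a K\"ahler resolution of a variety $X$, and $\alpha$ a pseudo-effective class on $X$.
\begin{enumerate}
\item If $F\geq 0$ is a non-zero $q$-exceptional $\R$-divisor, then some component of $F$ is covered by $q$-contracted curves $C$ with $F\cdot C<0$.
\item If $F\geq0$ is $q$-exceptional, then $N(q^*\alpha+F)=N(q^*\alpha)+F$.
\item Let $X$ be $\Q$-factorial, $N(\alpha):=q_*N(q^*\alpha)$ and $P(\alpha):=\alpha-N(\alpha)$. Then $q^*P(\alpha)\equiv P(q^*\alpha)+H$, where $H\geq 0$ is $q$-exceptional.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (2) are \cite[Lemmas A.3 and A.5]{DHY23}. The definition in (3) does not depend on $q$ \cite[Lemma A.7]{DHY23}. Write $H:=N(q^*\alpha)-q^*N(\alpha)=H^+-H^-$, where $H^\pm\geq 0$ have no common component. Then $q^*P(\alpha)+H^-\equiv P(q^*\alpha)+H^+$. If $H^-\neq0$, a general curve given by (1) for $H^-$ is negative on the left side and non-negative on the right side. So $H^-=0$.
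\end{proof}

\begin{remark}\label{rmk:wlc}
Let $X\bir X^{\rm m}$ be a weak log canonical model of a generalized klt pair, with adjoint classes $\alpha$ and $\alpha^{\rm m}$. By \cite[Lemma 2.12(1)]{DHY23} this map extracts no divisor, and on a common resolution $\mu:V\to X$, $q:V\to X^{\rm m}$ we have
\[\mu^*\alpha\equiv Q+N',\qquad Q:=q^*\alpha^{\rm m},\]
where $N'\geq0$ is $q$-exceptional. By Lemma \ref{lem:BZ}(2) this is the Boucksom-Zariski decomposition. In dimension $3$, the restriction of $Q$ to a $q$-exceptional prime divisor $S$ is pulled back from a curve or a point. It is therefore zero or a positive multiple of the class of a fiber. So $Q$ is effective on $S$ and is not wild on $S$.
\end{remark}

\subsection{Nef Classes on Surfaces}
\begin{lemma}\label{lem:surface}
Let $\gamma$ be a nef class on a smooth compact K\"ahler surface $S$.
\begin{enumerate}
\item If $\gamma$ is not wild, then $\{\gamma\cdot\Gamma\;:\;\Gamma\subset S\text{ a curve}\}$ is locally finite.
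\item Let $\gamma$ be wild, and let $\Omega_\gamma$ be the real span of the rational $(1,1)$ classes orthogonal to $\gamma$. Then $\Omega_\gamma$ is negative definite. No class in $\gamma+\Omega_\gamma$ is effective, and every pseudo-effective class in $\gamma+\Omega_\gamma$ has positive part $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is clear if $\gamma$ is a multiple of a rational class. Otherwise $\gamma^2>0$, so $\gamma-\omega$ is pseudo-effective for some K\"ahler class $\omega$. Then $\omega\cdot\Gamma\leq\gamma\cdot\Gamma$ for all but finitely many $\Gamma$, and curves of bounded $\omega$-degree lie in finitely many cohomology classes.

(2) By the Hodge index theorem, $\gamma^\perp$ is negative semi-definite and its isotropic vectors form the line $\R\gamma$. The radical of $\Omega_\gamma$ is thus a rational subspace of $\R\gamma$, so it is zero. Hence $\Omega_\gamma$ is negative definite and $\gamma\notin\Omega_\gamma$. If an effective $\R$-divisor is orthogonal to $\gamma$, then so are its components, and its class lies in $\Omega_\gamma$. This class is therefore not in $\gamma+\Omega_\gamma$. Finally, let $\delta\in\gamma+\Omega_\gamma$ be pseudo-effective. Both $P(\delta)$ and $N(\delta)$ are orthogonal to $\gamma$. So $P(\delta)\in\R\gamma$ and $N(\delta)\in\Omega_\gamma$, which gives $P(\delta)=\gamma$.
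\end{proof}

\section{Threefold generalized MMP without bigness}

\subsection{Divisors of Small Log Discrepancy}\label{ss:stable}
In this subsection and the next, $X_0\bir X_1\bir\cdots$ is a sequence of flips of strongly $\Q$-factorial generalized klt K\"ahler 3-folds $(X_i,B_i+\bbeta)$ with adjoint classes $\alpha_i$. We put $a_i(E):=a(E,X_i,B_i+\bbeta)$. A divisor is called \emph{exceptional} if it is exceptional over one, equivalently all, of the $X_i$. The results of this subsection need no assumption on $\bbeta$.

\begin{lemma}\label{lem:top}
Let $Y$ be a compact complex 3-fold which is a rational homology manifold, and let $A\subset Y$ be a closed analytic subset of dimension $\leq1$. Then the number $n(A)$ of curves in $A$ depends only on the topological space $Y\setminus A$.
\end{lemma}
\begin{proof}
We use rational coefficients. For an open neighborhood $O$ of $A$, duality gives $H^j(O,O\setminus A)\cong H_{6-j}(A)=0$ for $j=2,3$. Hence $\varinjlim_O H^2(O\setminus A)\cong H^2(A)$, which has dimension $n(A)$. The sets $O\setminus A$ are exactly the complements of the compact subsets of $Y\setminus A$.
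\end{proof}

\begin{proposition}\label{pro:stable}
For each $t\leq 2$, the set of exceptional divisors $E$ with $a_i(E)\leq t$ is independent of $i\gg0$. For each $t<2$, the same holds for the set of exceptional divisors with $a_i(E)<t$.
\end{proposition}
\begin{proof}
These sets decrease with $i$, and they are finite if $t\leq 1$. So we may assume that $t>1$ and that the set of exceptional divisors with $a_i\leq1$ does not depend on $i$. Extracting them by Theorem \ref{thm:known}(1), we get crepant models $(Y_i,\Delta_i+\bbeta)$ with $\Delta_i\geq 0$, which are isomorphic to each other in codimension $1$. Let $\mathcal V$ be the set of divisors exceptional over the $Y_i$. Then $a(E,Y_i)\geq a(E,Y_i,\Delta_i)\geq a_i(E)>1$ for $E\in\mathcal V$. So $Y_i$ is terminal and has isolated singularities.

We replace $Y_i$ by a small modification whose analytic local rings are all $\Q$-factorial. It is obtained by applying \cite[Corollary 4.5$'$]{Kaw88} repeatedly at the singular points. The process stops because each new curve gives a new divisor of log discrepancy $2$ over a singular point, and there are finitely many of those. Now $Y_i$ is a rational homology manifold \cite[Lemma 4.2]{Kol89}. It may not be K\"ahler, but this will not matter.

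Write $\Delta_i=\sum_jb_{ij}T_j$, where the $T_j$ are the components of $\Delta_0$. The numbers $b_{ij}\in[0,1)$ are non-increasing in $i$. Let $w:(1,\infty)\to\Z_{\geq0}$ be zero on $(2,\infty)$, and be given on $(1,2]$ by one of the formulas
\[w(a)=1,\qquad w(a)=\Big\lfloor\frac{2-a}{2-t}\Big\rfloor,\qquad w(a)=\max\Big\{0,\Big\lceil\frac{2-a}{2-t}\Big\rceil-1\Big\},\]
the last two for $t<2$. The condition $w(a)>0$ means $a\leq 2$, $a\leq t$ and $a<t$, respectively. So it suffices to show that, for $i\gg0$, we have $w(a_i(E))=w(a_{i+1}(E))$ for all $E\in\mathcal V$.

In each case $w$ is non-increasing, and $u(x):=w(2-x)-w(2)$ satisfies $u(x+y)\geq u(x)+u(y)$ for $x,y\geq0$ with $x+y<1$. After dropping finitely many flips, the integers $w(1+k(1-b_{ij}))$ with $k\geq1$ are independent of $i$. Put
\[e_j:=u(b_{ij})+\sum_{k\geq2}w(1+k(1-b_{ij}))\in\Z_{\geq 0}.\]

If $T_j$ is smooth at the general point of a curve $C\subset T_j$, the \emph{$k$-th echo} of $T_j$ along $C$ is the last divisor produced by the following $k$ blow ups: first blow up $C$, and then repeatedly blow up the intersection of the newest exceptional divisor with the strict transform of $T_j$. Its log discrepancy for $(Y_i,b_{ij}T_j)$ is $1+k(1-b_{ij})$.

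Fix $i$, and take a log resolution $\hat Y\to Y_i$ on which the strict transforms of the $T_j$ are disjoint. Its exceptional divisors have negative coefficients in the crepant boundary. Let $A\subset Y_i$ be a closed analytic set of dimension $\leq1$ containing their images. The formula for discrepancies under blow ups of an snc pair shows the following. A divisor with $a_i\leq2$ which is exceptional over $\hat Y$ has a curve as its center. Each curve is the center of finitely many such divisors. If this curve lies on an exceptional divisor of $\hat Y\to Y_i$, then it also lies on the strict transform of some $T_j$. Consequently:
\begin{itemize}
\item only finitely many $E\in\mathcal V$ with $a_i(E)\leq2$ have center in $A$;
\item any other $E\in \mathcal V$ with $a_i(E)\leq 2$ is either the blow up of a curve $C\not\subset A\cup\bigcup T_j$, and then $a_i(E)=2$, or the $k$-th echo of some $T_j$ along a curve $C\not\subset A$, and then $a_i(E)=1+k(1-b_{ij})$.
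\end{itemize}
Let $\hat T_j\to T_j$ be a resolution which is an isomorphism outside $A$. For a curve $C\subset Y_i$, let $m_j(C)$ be the number of curves on $\hat T_j$ which dominate $C$.

\begin{claim}\label{clm:curve}
For every curve $C\subset Y_i$ we have
\[\sum_{E\text{ with center }C}w(a_i(E))\geq w(2)+\sum_je_jm_j(C),\]
with equality if $C\not\subset A$.
\end{claim}
\begin{proof}
The equality follows from the description above. In general, let $G$ be the divisor obtained by blowing up $C$. Then
\[1<a_i(G)\leq 2-\sum_j b_{ij}\mult_CT_j\leq 2-\sum_j b_{ij}m_j(C).\]
So $w(a_i(G))\geq w(2)+\sum_j m_j(C)u(b_{ij})$. The terms of $e_j$ with $k\geq2$ vanish unless $b_{ij}\geq\frac12$. By the displayed inequality, at most one such $T_j$ contains $C$, and it has multiplicity one along $C$. Its echoes with $k\geq 2$ are different from $G$ and satisfy $a_i\leq1+k(1-b_{ij})$. They supply the remaining terms.
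\end{proof}

Let $n_j(A)$ be the number of curves on $\hat T_j$ which are mapped into $A$, and define
\[d_i:=\sum_{\substack{E\in\mathcal V\\ \text{centered in }A}}w(a_i(E))-w(2)\,n(A)+\sum_je_j\big(\dim H^2(\hat T_j,\Q)-n_j(A)\big).\]
This integer does not depend on the $\hat T_j$. By the equality in Claim \ref{clm:curve}, it does not change when $A$ is enlarged. The curves contracted by $\hat T_j\to T_j$ are linearly independent in $H^2(\hat T_j,\Q)$, so
\[\dim H^2(\hat T_j,\Q)-n_j(A)\geq-\sum_{C\subset A}m_j(C).\]
Hence $d_i\geq0$ by Claim \ref{clm:curve}.

To compare $d_i$ and $d_{i+1}$, choose the sets $A\subset Y_i$ and $A'\subset Y_{i+1}$ so large that $Y_i\setminus A\cong Y_{i+1}\setminus A'$, and use the same $\hat T_j$ for both. Then $n_j(A)=n_j(A')$, and $n(A)=n(A')$ by Lemma \ref{lem:top}. A divisor is centered in $A$ if and only if it is centered in $A'$. The divisors of $\mathcal V$ not centered in $A$ have the same weight for $i$ and $i+1$, by the description above. Therefore
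\[d_i-d_{i+1}=\sum_{E\in\mathcal V}\big(w(a_i(E))-w(a_{i+1}(E))\big).\]
All terms are non-negative. As the $d_i$ are non-negative integers, all terms vanish for $i\gg0$.
\end{proof}

\begin{corollary}\label{cor:open}
There is a closed analytic set $A\subset X_0$ of dimension $\leq1$ such that every $X_0\bir X_i$ is an open embedding on $X_0\setminus A$, and $X_0\setminus A$ meets no flipping or flipped curve.
\end{corollary}
\begin{proof}
Let $\nu$ be a log resolution of $(X_0,B_0+\bbeta)$. All but finitely many curves $C\subset X_0$ are not contained in $\nu(\Ex(\nu))$ and lie on at most one component of $B_0$. The divisor $G$ obtained by blowing up such a curve has $a_0(G)=2-b$, where $b$ is $0$ or a coefficient of $B_0$. If the strict transform of $C$ first becomes a flipping curve on $X_i$, then $a_i(G)=2-b<a_{i+1}(G)$. By Proposition \ref{pro:stable} this happens for only finitely many $i$. So only finitely many curves of $X_0$ ever become flipping curves. Their union $A$ has the required property, by induction on $i$.
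\end{proof}

\begin{corollary}\label{cor:negative}
Let $(X,B+\bbeta)$ be a strongly $\Q$-factorial generalized klt K\"ahler 3-fold whose adjoint class $\alpha$ is pseudo-effective. Then all but finitely many curves $C$ with $\alpha\cdot C<0$ lie in $\Supp N(\alpha)$.
\end{corollary}
\begin{proof}
Run an MMP with scaling of $\omega$ as in Theorem \ref{thm:known}(4). The divisors it contracts are components of $N(\alpha)$, by Lemma \ref{lem:BZ}(2). Apply Corollary \ref{cor:open} after the last divisorial contraction. We obtain a closed analytic set $Z\subset X$, the union of $\Supp N(\alpha)$ and a set of dimension $\leq1$, outside of which all steps are isomorphisms. Let $\lambda$ be a scaling number. On a resolution of the corresponding map, the pullback of $\alpha+\lambda\omega$ is the sum of a nef class and an effective divisor lying over $Z$. So $(\alpha+\lambda\omega)\cdot C\geq0$ for every curve $C\not\subset Z$. Since the scaling numbers reach or tend to $0$, we get $\alpha\cdot C\geq0$.
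\end{proof}

\subsection{Termination of Flips}\label{ss:term}
To each curve $C\subset X_i$ we attach a divisor $G_C$ with center $C$. Let $q:V\to X_i$ be a log resolution which dominates the blow up of $C$. Let $\Sigma$ be a general hypersurface germ through a general point $x\in C$. Then $(\Sigma,x)$ is a klt surface germ and $q^{-1}\Sigma\to\Sigma$ is a resolution. Its exceptional curves $F_1,\dots,F_m$ are the components of the fibers over $x$ of the divisors with center $C$. Pullbacks and discrepancies commute with restriction to $\Sigma$.

If $\Sigma$ is smooth, let $G_C$ be the divisor obtained by blowing up $C$. Otherwise let $G_C$ be the divisor containing some curve of the minimal resolution of $\Sigma$. In both cases $a(G_C,X_i)\leq2$.

\begin{lemma}\label{lem:slice}
There is an integer $r>0$, independent of $i$, $C$ and $V$, such that all entries of the matrix $-r(F_k\cdot F_l)^{-1}$ are positive integers.
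\end{lemma}
\begin{proof}
The entries are positive because the configuration is connected and negative definite. Up to sign, the determinant of $(F_k\cdot F_l)$ is that of the minimal resolution of $\Sigma$. So it suffices to bound the weighted dual graph of the minimal resolution.

Let $\epsilon>0$ be a lower bound for $a_0$, and let $e$ be the number of exceptional divisors with $a_0\leq1$. A curve $F$ of the minimal resolution satisfies $\epsilon\leq a(F,\Sigma)\leq1$. So it comes from one of these $e$ divisors, and adjunction gives $-F^2\leq2/\epsilon$. As $x$ moves in a Zariski open subset of $C$, monodromy acts on the weighted dual graph of $q^{-1}\Sigma$, and hence on that of the minimal resolution. It permutes transitively the curves coming from one divisor. The minimal graph is a chain, or a tree with a single fork which has three branches \cite[Theorem 4.7]{KM98}. So the orbits have at most $3$ elements, and there are at most $3e$ vertices.
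\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:term}]
Suppose that $X=X_0\bir X_1\bir\cdots$ is an infinite sequence of flips. Put $\gamma=\bbeta_W$ in case (a) and $\gamma=Q$ in case (b). The pullback of $\gamma$ is never wild on a divisor which is exceptional over $W$. So in case (b) we may assume that $\Supp B_W\cup\Supp N$ is snc.

Take $A\subset X_0$ as in Corollary \ref{cor:open}, enlarged so that it contains $\nu(\Ex(\nu))$. Then $\nu^{-1}(A)$ is the union of $\Ex(\nu)$ and a set of dimension $\leq 1$. By Lemma \ref{lem:surface}(1), the monoid $\Lambda$ generated by the numbers $\gamma\cdot\Gamma$, for curves $\Gamma\subset\nu^{-1}(A)$, is locally finite.

\begin{claim}\label{clm:finite}
As $i$ varies and $C$ ranges over the flipped curves on $X_i$, the numbers $a_i(G_C)$ form a finite set.
\end{claim}
\begin{proof}
Choose $q:V\to X_i$ as above so that it also admits a morphism $p:V\to W$, and write $G=G_C$. The curves $F_k$ are mapped by $p$ into $\nu^{-1}(A)$. By Lemma \ref{lem:slice}, $r\,a(G,X_i)$ is an integer, and so is $r\mult_Gq^*D$ for every prime divisor $D\subset X_i$. Moreover, suppose that $\Psi$ is a $q$-exceptional $\R$-divisor such that $p^*\gamma+\Psi$ is the pullback of a class on $X_i$. Then $-\Psi\cdot F_k=\gamma\cdot p_*F_k\in\Lambda$ for all $k$, and so $r\mult_G\Psi\in\Lambda$.

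In case (a), take $\Psi=\Phi$ as in \eqref{eq:Phi}. Then
\begin{equation}\label{eq:a}
0<a_i(G)=a(G,X_i)-\mult_Gq^*B_i-\mult_G\Phi.
\end{equation}
The three terms on the right lie in $[0,2]$ and in fixed locally finite sets. The claim follows.

In case (b), let $N_i$ be the pushforward of $N$ to $X_i$ and put
\[\Psi:=p^*N-q^*N_i-\sum_{E\subset V}(a_i(E)-a_0(E))E.\]
This divisor is $q$-exceptional and $p^*Q+\Psi\equiv q^*(\alpha_i-N_i)$. Since $a(G,W,B_W-N)=a_0(G)+\mult_Gp^*N$, we get
\[0<a_i(G)=a(G,W,B_W-N)-\mult_Gq^*N_i-\mult_G\Psi.\]
The log discrepancies of the fixed snc sub-klt pair $(W,B_W-N)$ are non-negative integral combinations of finitely many positive numbers. So again the three terms lie in fixed locally finite sets. Choose $\delta>0$ such that $(W,B_W+\delta N)$ is sub-klt. Then $\delta\mult_Gp^*N\leq a_0(G)\leq2$. Hence the first term is at most $2+2/\delta$, and so are the other two.
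\end{proof}

If $C\subset X_i$ is a flipped curve and $t=a_i(G_C)$, then $a_{i-1}(G_C)<t$. By Proposition \ref{pro:stable}, each value $t<2$ arises in this way for only finitely many $i$. By Claim \ref{clm:finite}, after dropping finitely many flips we have $a_i(G_C)=2$ for every flipped curve. Equation \eqref{eq:a} is valid in both cases, and it gives $\mult_{G_C}\Phi=0$. Since $-\Phi\cdot F_k\geq0$ for all $k$ and the entries in Lemma \ref{lem:slice} are positive, no component of $\Phi$ has center $C$.

Call a curve on $X_i$ \emph{bad} if it is the center of a divisor $E$ with $a_i(E)<a(E,X_i,B_i)$, that is, if it lies in $q(\Supp\Phi)$. Each $X_i$ has finitely many bad curves, and we have just seen that no flipped curve is bad. So the number of bad curves never increases, and it drops whenever a flipping curve is bad. We may therefore assume that no flipping curve is bad.

Let $C\subset X_i$ be a flipping curve. A curve on $V$ which dominates $C$ is not contained in $\Supp \Phi$, so $\bbeta_{X_i}\cdot C\geq0$ by \eqref{eq:Phi}. Hence $(K_{X_i}+B_i)\cdot C<0$. We have obtained an infinite sequence of $(K_{X_i}+B_i)$-flips, contrary to Theorem \ref{thm:known}(5).

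It remains to check the three special cases. If $\alpha$ is big, then (b) holds on a suitable $W$ with $Q$ K\"ahler. If $B+\bbeta_X$ is big, choose $W$ so that $\nu^*(B+\bbeta_X)\equiv\omega+F$ with $\omega$ K\"ahler and $F\geq0$. For $0<\epsilon\ll1$, the pair with boundary $(1-\epsilon)B+\epsilon\nu_*F$ and nef part $(1-\epsilon)\bbeta+\epsilon\bar\omega$ is generalized klt, has adjoint class $\alpha$, and satisfies (a). Finally, if a positive combination of nef rational classes has square zero on a surface, then these classes are proportional there by the Hodge index theorem. So (a) holds if $\bbeta_W$ is NQC.
\end{proof}

\subsection{Existence of Log Terminal Models}\label{ss:ltm}
We run an ordinary MMP with scaling of the nef part. If it stops before a minimal model is reached, it exhibits the obstruction.

\begin{theorem}\label{thm:obstruction}
Let $(W,B_W+\bbeta)$ be a generalized klt pair, where $W$ is a smooth compact K\"ahler 3-fold and $\bbeta$ descends to $W$. Assume that its adjoint class is pseudo-effective, with Boucksom-Zariski decomposition $P+N$, and that there is no log terminal model. Then $N$ has a component $S$ which is a rational surface and has a resolution $\hat S$ such that $\lambda:=\bbeta_W|_{\hat S}$ is wild, $K_{\hat S}\cdot\lambda=0$ and $P|_{\hat S}\in\lambda+\Omega_\lambda$.
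\end{theorem}
\begin{proof}
Start with $(X,B)=(W,B_W)$, and write $\alpha$ for the adjoint class on $X$. Let $s\in[0,1]$ be the largest number such that
\[L:=\bbeta_X+s(K_X+B)\]
is nef. Thus $\alpha=L+(1-s)(K_X+B)$. Suppose that $s<1$ and that there is an extremal ray $R$ with $L\cdot R=0>(K_X+B)\cdot R$. Then $\alpha\cdot R<0$, and the contraction of $R$ is bimeromorphic because $\alpha$ is pseudo-effective. We perform the divisorial contraction or the flip. The transform of $L$ is nef, so we may repeat the procedure.

Each step belongs both to an $\alpha$-MMP and to a $(K_X+B)$-MMP. So the process stops, by Theorem \ref{thm:known}(5). It cannot stop with $s=1$, since $X$ would be a log terminal model. We have thus reached a model $W\bir X$ on which $s<1$ and $L$ is positive on every $(K_X+B)$-negative extremal ray.

Write $\alpha=P_X+N_X$ as in Lemma \ref{lem:BZ}(3). Let $p:V\to W$, $q:V\to X$ be a common log resolution on which the strict transforms of the components of $N$ are smooth. By Lemma \ref{lem:BZ}(2), the pullbacks of the two adjoint classes have the same positive part $P_V$, and $N_X$ is the pushforward of $N$. We have
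\begin{equation}\label{eq:three}
q^*\bbeta_X\equiv\bbeta_V+\Phi,\qquad q^*P_X\equiv P_V+H',\qquad p^*P\equiv P_V+H,
\end{equation}
where $\Phi,H'\geq0$ are $q$-exceptional and $H\geq0$ is $p$-exceptional. Every $p$-exceptional divisor is $q$-exceptional.

If $\frac1n<1-s$, then $L+\frac1n(K_X+B)$ is not nef, so it is negative on some extremal ray. This ray is $(K_X+B)$-negative. By Theorem \ref{thm:known}(2), applied to $(X,B)$, it is spanned by a rational curve $C_n$ with
\[0<L\cdot C_n<-\tfrac1n(K_X+B)\cdot C_n\leq\tfrac6n,\qquad\alpha\cdot C_n<0.\]
Passing to a subsequence, the $C_n$ span distinct rays. By Corollary \ref{cor:negative} we may assume that they all lie on one component $S$ of $N_X$. Let $\tilde S$ be the minimal resolution of the normalization of $S$. Let $\hat S\subset V$ be the strict transform of $S$; it dominates $\tilde S$.

\begin{claim}\label{clm:bounded}
The surface $S$ is rational. After discarding finitely many $n$, the degrees of $K_X$ and of each component of $B+N_X$ on the curves $C_n$ are bounded. So are the degrees of $K_{\tilde S}$ on their strict transforms $\tilde C_n$.
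\end{claim}
\begin{proof}
Adjunction gives $(K_X+S)|_{\tilde S}\equiv K_{\tilde S}+\Theta$ with $\Theta\geq0$, since the different is effective and $\tilde S$ is a minimal resolution. By \eqref{eq:three}, $P_X|_{\hat S}$ is pseudo-effective. So after discarding finitely many $n$ we may assume that $P_X\cdot C_n\geq0$, and that $C_n$ is not contained in the singular locus of $S$, in the image of $\Theta$, or in a component of $B+N_X$ other than $S$.

Let $b<1$ and $c>0$ be the coefficients of $S$ in $B$ and $N_X$. From $\alpha\cdot C_n<0$ we get
\begin{equation}\label{eq:N}
0\leq(N_X-cS)\cdot C_n<-c\,S\cdot C_n.
\end{equation}
The contraction of the ray of $C_n$ does not map $S$ to a point, because $S$ contains curves from other rays. So $\tilde C_n^2\leq0$, and therefore
\[-2\leq K_{\tilde S}\cdot\tilde C_n\leq(K_X+B)\cdot C_n+(1-b)\,S\cdot C_n-(B-bS)\cdot C_n<0.\]
Each of the three summands is non-positive, so each is bounded. This bounds the degrees of $K_{\tilde S}$, of $S$, of the other components of $B$, and of $K_X$. Then \eqref{eq:N} bounds the degrees of the other components of $N_X$.

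The K\"ahler surface $\tilde S$ has infinitely many $K_{\tilde S}$-negative curves. So it has Kodaira dimension $-\infty$ and is birationally ruled. If it were irrational, its rational curves would lie in fibers of the ruling and would have only finitely many classes. Hence it is rational.
\end{proof}

The strict transforms $\hat C_n\subset\hat S$ have distinct classes, so their degrees with respect to an ample class $h$ tend to infinity. Passing to a subsequence, $\hat C_n/(h\cdot\hat C_n)$ converges to a class $\xi\neq0$. It is nef because the $\hat C_n$ are distinct curves. It is orthogonal to every class with bounded degrees on the $\hat C_n$.

In particular $\xi$ is orthogonal to the non-zero nef class $\lambda:=L|_{\hat S}$. By the Hodge index theorem, $\lambda$ is a positive multiple of $\xi$ and $\lambda^2=0$. The positive numbers $\lambda\cdot\hat C_n$ tend to $0$, so $\lambda$ is wild. By Claim \ref{clm:bounded} we have $K_{\hat S}\cdot\lambda=K_{\tilde S}\cdot L|_{\tilde S}=0$, and the restrictions of $K_X$ and of the components of $B+N_X$ lie in $\Omega_\lambda$. Hence
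\[\bbeta_X|_{\hat S}\in\lambda+\Omega_\lambda,\qquad P_X|_{\hat S}\in\lambda+\Omega_\lambda.\]

Now restrict the first two relations in \eqref{eq:three} to $\hat S$ and intersect with $\lambda$. The left sides give $0$, and all terms on the right are non-negative. So $\Phi|_{\hat S}$ and $H'|_{\hat S}$ are supported on $\lambda$-trivial curves, and the nef class $\bbeta_V|_{\hat S}$ is a multiple of $\lambda$. Since $\lambda\notin\Omega_\lambda$, we obtain
\[\bbeta_V|_{\hat S}=\lambda,\qquad P_V|_{\hat S}\in\lambda+\Omega_\lambda.\]
By the third relation in \eqref{eq:three}, the following claim completes the proof.

\begin{claim}
$H|_{\hat S}$ is supported on $\lambda$-trivial curves.
\end{claim}
\begin{proof}
Suppose that a component $E_0$ of $H$ meets $\hat S$ along a curve $\Gamma$ with $\lambda\cdot\Gamma>0$. The class $\lambda$ is pulled back both from $W$ and from $X$. So $\Gamma_W:=p(\Gamma)$ and $\Gamma_X:=q(\Gamma)$ are curves, and they are the images of $E_0$.

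By what we have just proved, $E_0$ is not a component of $\Phi$ or of $H'$. The fiber of $q$ over a general point of $\Gamma_X$ is connected, and its curves move in families covering divisors. So $\bbeta_V$ and $P_V$ are non-negative on these curves, i.e.\ $\Phi$ and $H'$ are non-positive on them. Hence each of $\Phi$, $H'$ either contains this fiber or is disjoint from it. They do not contain the curves of the fiber which lie on $E_0$, so both are disjoint from it. Thus $\bbeta_V$ and $P_V$ are trivial on all curves of this fiber.

Let $\mathcal E$ be the set of prime divisors $E\subset V$ with $p(E)=\Gamma_W$. Suppose that $E\in\mathcal E$ satisfies $q(E)=\Gamma_X$. The class $\bbeta_V|_E$ is the pullback of a class of positive degree on $\Gamma_W$, and it is trivial on the general fibers of $q|_E$. So $p|_E$ and $q|_E$ have the same Stein factorization. It follows that $P_V$ is trivial on the general fibers of $p|_E$. It also follows that, if $E'\in\mathcal E$ meets $E$ along a curve dominating $\Gamma_W$, then this curve dominates $\Gamma_X$. As $E'$ is $q$-exceptional, $q(E')=\Gamma_X$.

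The fibers of $p$ are connected, so starting from $E_0$ we reach every member of $\mathcal E$. Thus $P_V$, and hence $H$, is trivial on all curves of the fiber of $p$ over a general point of $\Gamma_W$. On a general transversal surface these curves have a negative definite intersection matrix. So no component of $H$ belongs to $\mathcal E$, a contradiction.
\end{proof}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (1)$\Rightarrow$(2) is trivial, and (4)$\Rightarrow$(1) follows from Theorem \ref{thm:known}.

(2)$\Rightarrow$(3). Use the notation of Remark \ref{rmk:wlc}, with $V$ admitting a morphism $p:V\to W$. Then $N=p_*N'$, so the strict transform of a component $S$ of $N+\Ex(\nu)$ is $q$-exceptional. Hence $Q$ is effective on it. By Lemma \ref{lem:BZ}(3), $p^*P\equiv Q+H$, where $H\geq0$ is $p$-exceptional. So $P$ is effective on $S$.

(2)$\Rightarrow$(4). Let $X'$ be the model reached after the last divisorial contraction of the given MMP. In Remark \ref{rmk:wlc}, choose $V$ to be also a log resolution $\mu':V\to X'$. Then $\mu^*\alpha\equiv\mu'^*\alpha'+F$, where $\alpha'$ is the adjoint class of $X'$ and $F\geq0$ is $\mu'$-exceptional. The support of $F$ contains every divisor contracted by the MMP. By Lemma \ref{lem:BZ}(2) we have $F\leq N'$, and $\mu'^*\alpha'\equiv Q+(N'-F)$. A $\mu'$-exceptional divisor is either $\mu$-exceptional or a component of $F$. In both cases it is $q$-exceptional, so $Q$ is not wild on it. Now Theorem \ref{thm:term}(b) applies to $X'$.

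Finally, assume that (1) fails. For $0<\epsilon\ll1$, put $B'=B_W^{\geq0}+\epsilon\Ex(\nu)$. Then $(W,B'+\bbeta)$ is generalized klt with adjoint class $\nu^*\alpha+F$, where $F\geq0$ has support $\Ex(\nu)$. By \cite[Lemma 2.12(7)]{DHY23}, a log terminal model of this pair would be one of $(X,B+\bbeta)$, so there is none. By Lemma \ref{lem:BZ}(2), its positive part is $P$ and its negative part is $N+F$. Theorem \ref{thm:obstruction} and Lemma \ref{lem:surface}(2) show that (3) fails, and they give the last assertion of the theorem.
\end{proof}

\subsection{Pairs Without Minimal Models}\label{ss:example}
Let $E=\C/\Z[i]$ and $A=E\times E$, and let $C$ be the smooth plane quartic with affine equation $y^4=x^4-1$. Let $G=\langle g\rangle\cong\Z/4\Z$ act on $A\times C$ by
\[g(z_1,z_2;x,y)=(iz_1,iz_2;x,iy).\]
On $C$, both $g$ and $g^2$ fix exactly the four points $c$ with $y=0$, and $y$ is a local coordinate there. On $A$, the element $g^2$ has $16$ fixed points. Four of them are fixed by $g$, and the others form six orbits.

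Let $Z$ be the blow up of $A\times C$ at the $64$ fixed points of $g^2$. At each of these points the stabilizer acts on the tangent space by scalars. So $X:=Z/G$ is a smooth projective 3-fold, and $\pi:Z\to X$ is ramified exactly along the exceptional planes.

Over each point $c$ these planes give ten disjoint planes in $X$. Four of them, $R_{c,j}$, have ramification index $4$ and normal bundle $\mathcal O(-4)$. The other six, $T_{c,k}$, have index $2$ and normal bundle $\mathcal O(-2)$. Let $S_c\subset X$ be the image of the strict transform of $A\times\{c\}$. It is a smooth surface which meets each of the ten planes transversally along a line. The fiber of $X\to C/G$ over the image of $c$ is defined by $y^4$, so it equals
\begin{equation}\label{eq:fiber}
4S_c+\sum_jR_{c,j}+2\sum_kT_{c,k}.
\end{equation}

The form $dx/y^2$ is holomorphic on $C$, and its divisor is the sum of the four points $c$. The 3-form $dz_1\wedge dz_2\wedge dx/y^2$ is $G$-invariant. On $Z$ it vanishes to order $3$ along each exceptional plane. So on $X$ it has order $0$ along $R_{c,j}$, and order $1$ along $T_{c,k}$ and $S_c$. Therefore
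\[K_X\sim D:=\sum_c\Big(S_c+\sum_kT_{c,k}\Big).\]

Let $\ell=z_1+\sqrt2\,z_2$, and let $\gamma\in H^{1,1}(A,\R)$ be the class of the semi-positive $G$-invariant form $i\,d\ell\wedge d\bar\ell$. Then $\gamma$ is nef and $\gamma^2=0$. Its degrees on the diagonal and on $E\times\{0\}$ have ratio $3+2\sqrt2$, so $\gamma$ is wild. Since $\rho(A)=4=h^{1,1}(A)$, it is the class of an $\R$-divisor. Hence there is a nef $\R$-divisor $M$ on $X$ such that the class of $\pi^*M$ is the pullback of $\gamma$.

The divisor $M$ is trivial on all the planes and wild on each $S_c$. Every curve on $A$ has non-negative square, so it has positive $\gamma$-degree by Lemma \ref{lem:surface}(2). Thus the only $M$-trivial curves on $S_c$ are the ten disjoint lines $R_{c,j}\cap S_c$ and $T_{c,k}\cap S_c$.

\begin{lemma}\label{lem:example}
We have $N(K_X+M)=D$ and $P(K_X+M)\equiv M$. In particular $\kappa(X)=0$.
\end{lemma}
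\begin{proof}
Since $M$ is nef, $N(K_X+M)\leq D$. So the positive part is $P\equiv M+D'$ with $0\leq D'\leq D$. Fix $c$, and let $d$ be the coefficient of $S=S_c$ in $D'$. By \eqref{eq:fiber}, the class $D'|_S$ is a combination of the ten lines in which each $R_{c,j}\cap S$ has coefficient $-d/4$.

The class $P|_S$ is pseudo-effective, so by Lemma \ref{lem:surface}(2) its positive part is $M|_S$. Thus $D'|_S$ is the class of an effective divisor supported on $M$-trivial curves. The ten lines are linearly independent, so $d=0$.

If $d'$ is the coefficient of $T_{c,k}$ in $D'$, then $P|_{T_{c,k}}$ now has degree $-2d'$. It is pseudo-effective, so $d'=0$. Hence $D'=0$. Finally, any effective $\Q$-divisor $D''\sim_\Q K_X$ satisfies $D''\geq N(K_X+M)=D$, so $D''=D$ and $\kappa(X)=0$.
\end{proof}

Thus condition (3) of Theorem \ref{thm:main} fails on each $S_c$. The following direct argument works in all dimensions.

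\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $Y$ be an abelian variety of dimension $n-3$. We take the variety $X\times Y$ and the pullback of $M$. Suppose that there is a weak log canonical model $X^{\rm m}$. Let $\mu:V\to X\times Y$ and $q:V\to X^{\rm m}$ be a common resolution, and let $f:V\to X$ be the induced morphism. By Remark \ref{rmk:wlc}, the Boucksom-Zariski decomposition of $f^*(D+M)$ is $Q+N'$, where $Q$ is nef and pulled back from $X^{\rm m}$, and $N'$ is $q$-exceptional.

Since $f^*M$ is nef, $F:=f^*D-N'$ is effective, and $Q\equiv f^*M+F$. Write $\mu_*F=D'\times Y$ with $0\leq D'\leq D$. Restrict $Q$ to a general fiber of $V\to Y$ and push it forward to $X$. This shows that $M+D'$ is modified nef, so $D'=0$ by Lemma \ref{lem:example}. Now $F$ is effective, $\mu$-exceptional and $\mu$-nef, and hence $F=0$. Therefore $Q\equiv f^*M$ and $f^*D$ is $q$-exceptional.

Fix $c$ and put $D_0:=2S_c+\sum_kT_{c,k}$. Then $f^*D_0$ is effective and $q$-exceptional. By Lemma \ref{lem:BZ}(1) it is negative on some $q$-contracted curve. The image of this curve in $X$ is a curve $\Gamma$ with
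\[M\cdot\Gamma=0,\qquad D_0\cdot\Gamma<0.\]
So $\Gamma\subset\Supp D_0$, and $\Gamma$ either lies in some $T_{c,k}$ or is a line in some $R_{c,j}$. By \eqref{eq:fiber}, $2D_0\cdot\Gamma=-\sum_jR_{c,j}\cdot\Gamma$. This number is $0$ in the first case and $4$ in the second, a contradiction.

An MMP can be continued as long as the adjoint class is not nef; see \cite[Proposition 4.2]{HX26}, or \cite[\S4]{BZ16} in the projective category. Here it cannot end with a minimal model. It cannot end with a Mori fiber space either, since the adjoint class is pseudo-effective. So it is infinite, and all but finitely many of its steps are flips.
\end{proof}

\subsection{Connecting Minimal Models by Flops}\label{ss:flops}
By a \emph{flop} we mean the flip, with respect to some class, of a small extremal contraction on which the adjoint class is trivial.

\begin{proof}[Proof of Theorem \ref{thm:flops}]
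Let $\alpha_1,\alpha_2$ be the adjoint classes, and let $p:V\to X_1$, $q:V\to X_2$ be a common log resolution. The maps $p$ and $q$ have the same exceptional divisors, and $p^*\alpha_1\equiv q^*\alpha_2$ by the negativity lemma. Fix a K\"ahler class $\omega$ on $X_2$. Its transform $\omega_1$ is a class on $X_1$ \cite[Lemma 3.29]{DHY23}, and $p^*\omega_1\equiv q^*\omega+F$ with $F\geq0$ exceptional. Fix $\epsilon>0$ such that $(X_1,B_1+\bbeta+\epsilon\bar\omega)$ is generalized klt. Its adjoint class $\alpha_1+\epsilon\omega_1$ is big.

If $F=0$, then $\omega_1$ is nef with K\"ahler transform $\omega$, and $\phi$ is an isomorphism by \cite[Lemma 2.16]{DHY23}. Otherwise, by Lemma \ref{lem:BZ}(1), there is a $q$-contracted curve $C$ with $F\cdot C<0$. Then $\alpha_1\cdot p_*C=0$ and $\omega_1\cdot p_*C<0$. So the face $\alpha_1^\perp\cap\NA(X_1)$ has an extremal ray $R$ with $\omega_1\cdot R<0$.

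The ray $R$ is $(\alpha_1+\epsilon\omega_1)$-negative. Its contraction is small, since every $\omega_1$-negative curve lies in $p(\Supp F)$. Its flip is an $\alpha_1$-flop, and the transform of $\alpha_1$ is again nef. So we may repeat the argument, with the same $\omega$ and $\epsilon$, until we reach $X_2$. The resulting flops form a sequence of $(\alpha_1+\epsilon\omega_1)$-flips, which is finite by Theorem \ref{thm:term}.
\end{proof}

\begin{thebibliography}{OAI26b}

\bibitem[AHK07]{AHK07} V. Alexeev, C. Hacon and Y. Kawamata, \emph{Termination of (many) 4-dimensional log flips}, Invent. Math. \textbf{168} (2007), 433--448.

\bibitem[BH14]{BH14} C. Birkar and Z. Hu, \emph{Polarized pairs, log minimal models, and Zariski decompositions}, Nagoya Math. J. \textbf{215} (2014), 203--224.

\bibitem[BZ16]{BZ16} C. Birkar and D.-Q. Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016), 283--331.

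\bibitem[Bou04]{Bou04} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{37} (2004), 45--76.

\bibitem[CT23]{CT23} G. Chen and N. Tsakanikas, \emph{On the termination of flips for log canonical generalized pairs}, Acta Math. Sin. (Engl. Ser.) \textbf{39} (2023), 967--994.

\bibitem[DHY23]{DHY23} O. Das, C. Hacon and J. I. Y\'a\~nez, \emph{MMP for generalized pairs on K\"ahler 3-folds}, arXiv preprint, 2023 (revised version).

\bibitem[DO23]{DO23} O. Das and W. Ou, \emph{On the log abundance for compact K\"ahler threefolds}, Manuscripta Math. \textbf{173} (2024).

\bibitem[HW26]{HW26} C. Hacon and P. Wang, \emph{Termination of the K\"ahler MMP with scaling}, arXiv:2611.29683.

\bibitem[HX26]{HX26} C. Hacon and L. Xie, \emph{On the K\"ahler MMP and the transcendental base-point-free theorem}, arXiv:2607.24986.

\bibitem[HL22]{HL22} J. Han and Z. Li, \emph{Weak Zariski decompositions and log terminal models for generalized pairs}, Math. Z. \textbf{302} (2022), 707--741.

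\bibitem[Has26]{Has26} K. Hashizume, \emph{Full termination of MMP for klt pairs with big boundaries}, arXiv:2609.33679.

\bibitem[Kaw88]{Kaw88} Y. Kawamata, \emph{Crepant blowing-up of 3-dimensional canonical singularities and its application to degenerations of surfaces}, Ann. of Math. \textbf{127} (1988), 93--163.

\bibitem[Kaw92]{Kaw92} Y. Kawamata, \emph{Termination of log flips for algebraic 3-folds}, Internat. J. Math. \textbf{3} (1992), 653--659.

\bibitem[Kaw08]{Kaw08} Y. Kawamata, \emph{Flops connect minimal models}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 419--423.

\bibitem[Kol89]{Kol89} J. Koll\'ar, \emph{Flops}, Nagoya Math. J. \textbf{113} (1989), 15--36.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Les18]{Les18} J. Lesieutre, \emph{Some constraints on positive entropy automorphisms of smooth threefolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018); arXiv:1503.07834.

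\bibitem[OAI26a]{OAI26a} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprint, September 2026, github.com/openai/math.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{Termination of generalized log canonical flips on compact K\"ahler fourfolds}, preprint, October 2026, github.com/openai/math.

\end{thebibliography}
\end{document}
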